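# Sharp linear stability in Serrin's problem for the $p$-Laplacian, without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang and Zou proved stability in Serrin's problem for $-\Delta_pu=f(u)$ with exponent at most $1/4$, assuming that the domain and the low superlevel sets of $u$ are convex. We obtain the optimal exponent $1$ and remove all convexity assumptions. The boundary defect is measured only in $L^1$, and the constant is independent of $f$, which may change sign. We also prove a linear bound for the uniform distance from the boundary to a sphere.

## 1. Introduction

Let $N\ge2$. Let $g\in C([0,\infty))\cap C^1((0,\infty))$ satisfy $g(0)=0$ and $g'>0$ on $(0,\infty)$. Put $A(a)=g(|a|)a/|a|$ and $A(0)=0$. We consider weak solutions of

$$-\operatorname{div}A(\nabla u)=f(u)\ \text{ and }\ u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$

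The choice $g(t)=t^{p-1}$, $1<p<\infty$, gives the $p$-Laplacian. Serrin-type theorems say that $\Omega$ is a ball if $|\nabla u|$ is a positive constant on $\partial\Omega$. We measure the failure of this condition by

$$\varepsilon_q=\min_{c\in\mathbb R}\big\||\nabla u|-c\big\|_{L^q(\partial\Omega)}.$$

### Previous results

This account is based on [ZZ] and on my recollection of the literature, which I could not search.

* **Torsion problem ($p=2$, $f$ constant).** Brandolini, Nitsch, Salani and Trombetti [BNST] proved Hölder stability. Feldman [F] bounded the Fraenkel asymmetry linearly by an $L^2$ defect. Magnanini and Poggesi [MP] placed $\partial\Omega$ in an annulus of width $C\varepsilon_2^{\tau_N}$, with $\tau_2=1$ and $\tau_N<1$ for $N\geq3$. Gilsbach and Onodera [GO] proved linear estimates with the defect in Hölder norms.
* **Semilinear problem ($p=2$, $f$ locally Lipschitz).** Aftalion, Busca and Reichel [ABR] obtained a logarithmic rate. Ciraolo, Magnanini and Vespri [CMV] obtained a Hölder rate for a class of domains containing the convex ones. Both use a $C^1$ or Lipschitz norm of the defect.
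* **General $p$.** The best result I know is that of Zhang and Zou [ZZ, Theorem 1.1]. Suppose that $f\geq0$, that $\nabla u$ is $\alpha$-Hölder with constant $L$, and that $\{u>s\}$ is convex for $0\le s\le s_*$. If $\epsilon_0=\||\nabla u|-\mathbf c\|_{L^\infty(\partial\Omega)}<\min\{1,\mathbf c/4\}$, then $|\Omega\Delta B|\le C\epsilon_0^{\alpha/(2\alpha+2)}$ for a ball $B$ of the same volume.

### New results

Fix $d,\kappa>0$ and an increasing concave function $\omega$ with $\omega(0+)=0$. Call $(\Omega,u)$ **admissible** if:

* $\Omega\subset\mathbb R^N$ is a connected open set with $C^1$ boundary and diameter at most $d$;
* $u\in C^1(\overline\Omega)$ solves (1) for some continuous $f:[0,\infty)\to\mathbb R$;
* $|\nabla u(x)-\nabla u(y)|\le\omega(|x-y|)$ on $\overline\Omega$, and $|\nabla u|\ge\kappa$ on $\partial\Omega$.

Let $B_\Omega$ be the ball of volume $|\Omega|$ centered at the barycenter $z_\Omega$ of $\Omega$, and let $R_\Omega$ be its radius.

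**Theorem 1.** *Every admissible pair satisfies*

$$|\Omega\,\Delta\, B_\Omega|\le C\,\varepsilon_1. \tag{2}$$

*If $1\le q\le r\le\infty$ and $\frac1q-\frac1r<\frac1{N-1}$, then also*

$$\big\||x-z_\Omega|-R_\Omega\big\|_{L^r(\partial\Omega)}\le C\,\varepsilon_q. \tag{3}$$

*In particular, for $q>N-1$, $\partial\Omega$ lies in an annulus of width $C\varepsilon_q$. The constants depend only on $N,g,d,\kappa,\omega$, and in (3) on $q,r$.*

**Corollary 2.** *Under the hypotheses of [ZZ, Theorem 1.1], with the convexity hypothesis (c) deleted,*

$$|\Omega\Delta B_\Omega|+\max_{\partial\Omega}\big||x-z_\Omega|-R_\Omega\big|\le C(N,p,\mathbf c,L,\alpha,\operatorname{diam}\Omega)\,\epsilon_0 .$$

**Proposition 3 (optimality).**

*(a) For every $N$ and $p$, the bound $C\epsilon_0$ for the asymmetry cannot be replaced by $o(\epsilon_0)$, even for $f\equiv1$ and under all the hypotheses of [ZZ].*

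*(b) Estimate (3) fails for the torsion problem if $\frac1q-\frac1r>\frac1{N-1}$.*

For $p=2$, Theorem 1 improves the rates of [ABR, CMV] and uses weaker norms of the defect. To my knowledge, (2) is new even for the torsion problem, although the torsion results above use different a priori bounds and are not formally contained in ours. Our constants are not explicit, because one step uses compactness.

### Method and credit

Section 2 proves a "chord inequality", a quantitative form of Brock's local symmetry [B] that needs no convexity. The use of continuous Steiner symmetrization in Serrin's problem goes back to Brock and Henrot [BH], and our Step 1 there adapts the truncation argument of [CWZ, ZZ]. Section 3 reduces the problem to nearly spherical level sets. For such sets both sides of the chord inequality are quadratic in the perturbation (Section 4), which is the reason for the linear rate. Section 5 connects this to the boundary defect, using a hodograph transform in the spirit of Kinderlehrer and Nirenberg and Stampacchia's duality method.

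### Notation

Let $S=\mathbb S^{N-1}$, and let $\sigma_ex=x-2(x\cdot e)e$ for $e\in S$. Put

$$G(t)=\int_0^tg,\qquad h(t)=tg(t)-G(t),\qquad F(t)=\int_0^tf.$$

For vectors write $G(a)=G(|a|)$ and $h(a)=h(|a|)$, and define

$$\mathcal B(a,b)=G(a)-G(b)-A(b)\cdot(a-b)=G(a)-A(b)\cdot a+h(b). \tag{4}$$

The function $G$ is strictly convex on $\mathbb R^N$, with positive definite Hessian away from $0$. Hence $\mathcal B(a,b)>0$ for $a\ne b$, and $\mathcal B(a,b)\ge c|a-b|^2$ when $a,b$ lie in a compact subset of $\mathbb R^N\setminus\{0\}$.

We write $H=h(\nabla u)$ and $\nu=-\nabla u/|\nabla u|$. Since $\nabla u$ vanishes at a maximum point, $|\nabla u|\le\omega(d)$. We extend $u$ by zero to a Lipschitz function on $\mathbb R^N$.

## 2. The chord inequality

If $u(x)>0$ and $e\cdot\nabla u(x)>0$, define

$$\ell(x,e)=\min\{t>0:u(x+te)=u(x)\},\qquad x^e=x+\ell e,\qquad m(x,e)=\tfrac12(x+x^e)\cdot e.$$

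We call $[x,x^e]$ a *chord*. The function $\ell$ is lower semicontinuous, hence measurable. Set

$$\mathcal D(s)=\int_{\{u>s\}}\int_{\{e\cdot\nabla u(x)>0\}}\mathcal B\big(\nabla u(x),\sigma_e\nabla u(x^e)\big)\,de\,dx,$$

$$\Psi(x)=\int_{\{e\cdot\nu(x)<0\}}m(x,e)\,|e\cdot\nu(x)|\,de .$$

**Proposition 4.** *If $s>0$ is a regular value of $u$, then for every $\gamma\in\mathbb R$,*

$$\mathcal D(s)\le2\int_{\{u=s\}}(H-\gamma)\,\Psi\,d\mathcal H^{N-1}. \tag{5}$$

*Proof.* Fix $e$ and write $x=(x',y)$ with $y=x\cdot e$. Let $v\mapsto v^t$ be continuous Steiner symmetrization with respect to $\{y=0\}$. We use the parameter $t=1-\exp(-T)$, where $T$ is Brock's time. For nonnegative, compactly supported Lipschitz $v$, the following facts are known ([B]; see also [ZZ, §2.2]).

* **(S1)** On lines $x'=\text{const}$ and for $\lambda>0$, one has $\{v^t>\lambda\}=\{v>\lambda\}^t$ up to null sets. The map $M\mapsto M^t$ on subsets of $\mathbb R$ preserves measure and inclusions, and translates an interval with midpoint $m$ by $-tm$.
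* **(S2)** $v^t$ is Lipschitz with compact support, and $\|v^t-v\|_\infty=O(t)$.
* **(S3)** $\int G(\nabla v^t)\le\int G(\nabla v)$.

By (S1), symmetrization commutes with truncation. Also by (S1), a finite union of intervals with disjoint closures evolves, for small $t$, by translating each interval separately.

Define finite measures on $\mathbb H=\mathbb R^{N-1}\times(s,\infty)$ by

$$\mu_t(Q)=\int_{\{x:\,(x',u^t(x))\in Q\}}G(\nabla u^t)\,dx,$$

and let $\Theta(t)=\mu_0(\mathbb H)-\mu_t(\mathbb H)$. Put

$$\mathcal D_e=\int_{\{u>s,\ \partial_eu>0\}}\mathcal B\big(\nabla u(x),\sigma_e\nabla u(x^e)\big)dx,$$

$$\Phi_e=\int_{\{u=s,\ \partial_eu>0\}}(H-\gamma)\,m(x,e)\,|e\cdot\nu|\,d\mathcal H^{N-1}.$$

Inequality (5) follows by integration over $e\in S$ once we show that

$$\tfrac12(\mathcal D_e+\mathcal D_{-e})\le\liminf_{t\downarrow0}\frac{\Theta(t)}t\le\Phi_e+\Phi_{-e}. \tag{6}$$

*Step 1: the upper bound.* Let $\zeta_t=\max(u^t,s)-\max(u,s)$. It is $O(t)$ and supported in $\{u\ge s-O(t)\}$, so for small $t$ it is a valid test function in (1). By (4), $G(\nabla u^t)\ge A(\nabla u)\cdot\nabla u^t-H$, with equality at $t=0$. Therefore

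$$\Theta(t)\le-\int f(u)\zeta_t+\int H\,\big(1_{\{u^t>s\}}-1_{\{u>s\}}\big).$$

Continuity of $f$ and equimeasurability give

$$\int f(u)\zeta_t=\int\big[F(\max(u^t,s))-F(\max(u,s))\big]+o(t)=o(t).$$

By Sard's theorem, almost every line $x'=\text{const}$ is transversal to $\{u=s\}$. Such a line meets $\{u>s\}$ in a union $M$ of finitely many intervals $(y_j^-,y_j^+)$ with disjoint closures and midpoints $m_j$. By the area formula, their number $n(x')$ is integrable.

Since $M^t$ contains each translated interval and $|M^t|=|M|$, we have $|M^t\Delta M|\le Cn(x')t$. Dominated convergence gives

$$\frac1t\int H\big(1_{\{u^t>s\}}-1_{\{u>s\}}\big)\longrightarrow\int\sum_jm_j\big[H(x',y_j^-)-H(x',y_j^+)\big]dx'.$$

We may replace $H$ by $H-\gamma$ on the right. By the area formula, the limit is then $\Phi_e+\Phi_{-e}$.

*Step 2: $\mu_t\le\mu_0$ as measures.* Consider a box $Q=Q'\times(\lambda_1,\lambda_2]\subset\mathbb H$, where $Q'$ is a half-open cube. Restrict $\min\{(u-\lambda_1)_+,\lambda_2-\lambda_1\}$ to $Q'\times\mathbb R$ and extend it by repeated even reflection in the faces of $Q'$.

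Multiply this extension by a cutoff in $x'$ that equals $1$ on a block of $k^{N-1}$ copies of $Q'$, vanishes outside the concentric block of $(k+2)^{N-1}$ copies, and is Lipschitz uniformly in $k$. Symmetrization acts line by line, so (S3) gives

$$k^{N-1}\mu_t(Q)\le k^{N-1}\mu_0(Q)+O(k^{N-2}).$$

Hence $\mu_t(Q)\le\mu_0(Q)$. Open sets are countable disjoint unions of boxes, so $\mu_t\le\mu_0$ by outer regularity.

*Step 3: the lower bound.* The map $\Pi(x)=(x',u(x))$ from $\{u>s\}$ to $\mathbb H$ is proper and $C^1$, with Jacobian $\partial_eu$. Its regular values form an open set $\mathcal R$ of full measure.

Let $Q$ be a box with $\overline Q\subset\mathcal R$. For $(x',\lambda)\in\overline Q$, the section $\{y:u(x',y)>\lambda\}$ consists of finitely many separated intervals. Their endpoints $y_j^\pm(x',\lambda)$ are $C^1$, with $\partial_\lambda y_j^->0>\partial_\lambda y_j^+$. For small $t$, the endpoints for $u^t$ are $y_j^\pm-tm_j$, where $m_j=(y_j^-+y_j^+)/2$, and they have the same properties. Changing variables from $y$ to $\lambda$ gives

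$$\mu_t(Q)=\int_Q\sum_{j,\pm}L(Dy_j^\pm-tDm_j)\,dx'd\lambda,\qquad L(\xi,\tau)=|\tau|\,G\Big(\frac{\sqrt{1+|\xi|^2}}{|\tau|}\Big),$$

where $D=(\nabla_{x'},\partial_\lambda)$.

Fix $j$ and drop it from the notation. Let $a=\nabla u(x',y^-)$ and $b=\sigma_e\nabla u(x',y^+)$. Write $a=(a',a_N)$, and likewise for $b$ and $A$, so that $a_N,b_N>0$. With $Z(a)=(A'(a),h(a))$, direct differentiation gives

$$Dy^-=\frac{(-a',1)}{a_N},\quad Dy^+=-\frac{(-b',1)}{b_N},\quad\nabla L(Dy^-)=-Z(a),\quad\nabla L(Dy^+)=Z(b).$$

By (4),

$$\big(Z(b)-Z(a)\big)\cdot\frac{(-a',1)}{a_N}=\frac{\mathcal B(a,b)}{a_N}+A_N(b)-A_N(a).$$

Adding the same identity with $a$ and $b$ exchanged yields

$$-\frac d{dt}\Big|_{t=0}\sum_\pm L(Dy^\pm-tDm)=\big(Z(b)-Z(a)\big)\cdot Dm=\frac12\Big(\frac{\mathcal B(a,b)}{a_N}+\frac{\mathcal B(b,a)}{b_N}\Big).$$

Now $dx'd\lambda=|\partial_eu|\,dx$ and $\mathcal B(b,a)=\mathcal B(\sigma_eb,\sigma_ea)$. So $(\mu_0-\mu_t)(Q)/t$ converges to the contribution of $\Pi^{-1}(Q)$ to $\frac12(\mathcal D_e+\mathcal D_{-e})$.

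By Step 2, $\Theta(t)\ge\sum_i(\mu_0-\mu_t)(Q_i)$ for every finite disjoint family of such boxes. These families exhaust $\mathcal R$. Moreover, $\Pi^{-1}(\mathcal R)$ has full measure in $\{u>s,\ \partial_eu\ne0\}$, because $\Pi$ is a local diffeomorphism there. This proves (6). ∎

Place the origin in $\overline\Omega$, so that $|\Psi|\le|S|d$. Take $\gamma=h(c)$, where $c\in[\kappa,\omega(d)]$ realizes $\varepsilon_1$. As $s\downarrow0$, the surfaces $\{u=s\}$ converge to $\partial\Omega$ in $C^1$. Since $h$ is Lipschitz on $[\kappa,\omega(d)]$, (5) gives

$$\mathcal D(0)\le C\varepsilon_1. \tag{7}$$

## 3. Reduction to nearly spherical level sets

**Lemma 5.** *For an admissible pair, $u|_{\overline\Omega}$ has an extension $U\in C^1(\mathbb R^N)$ such that $\|U\|_{C^1}\le C$ and $\nabla U$ has modulus of continuity $C\omega$. Moreover $\mathcal H^{N-1}(\partial\Omega)\le C$, and hence $\varepsilon_1\le C\varepsilon_q$. Here $C=C(N,d,\kappa,\omega)$.*

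*Proof.* Let $x$ and $y=x+le$ belong to $\overline\Omega$. Suppose the open segment between them is not contained in $\Omega$. Then it either touches $\partial\Omega$ tangentially or leaves $\overline\Omega$ and returns. In both cases the closed segment contains points of $\overline\Omega$ with $\partial_eu\le0$ and with $\partial_eu\ge0$, so $|\partial_eu(x)|\le\omega(l)$.

Thus, whether or not the segment lies in $\Omega$, the derivative of the zero extension along it is almost everywhere within $\omega(l)$ of $\partial_eu(x)$. Hence

$$|u(y)-u(x)-\nabla u(x)\cdot(y-x)|\le l\,\omega(l).$$

This estimate and the bounds on $\nabla u$ are the hypotheses of Whitney's extension theorem in $C^{1,\omega}$ [St, Ch. VI], which provides $U$.

Mollifying $\nabla U$ gives a field $W$ with $|W-\nabla U|\le\kappa/2$ and $|DW|\le C$. Then

$$\tfrac\kappa2\mathcal H^{N-1}(\partial\Omega)\le-\int_{\partial\Omega}W\cdot\nu=-\int_\Omega\operatorname{div}W\le C.\qquad∎$$

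A *profile* is a function $R\in C^1([0,s_0])$, for some $s_0>0$, with $R>0$ and $R'<0$. We say that $u$ is *$\eta$-close to $R$* if $\{u>s_0\}$ has barycenter $0$ and

$$\{u>s\}=\{t\theta:\theta\in S,\ 0\le t<\rho(\theta,s)\}\qquad(0\le s\le s_0)$$

for a function $\rho$ with $\|\rho-R\|_{C^1(S\times[0,s_0])}\le\eta$.

**Proposition 6.** *Let $(\Omega_k,u_k)$ be admissible pairs with $\varepsilon_1\to0$. After rigid motions and passage to a subsequence, there is a profile $R$ such that $u_k$ is $\eta_k$-close to $R$, with $\eta_k\to0$.*

*Proof.* Arrange that $0\in\partial\Omega_k$, with inner normal $e_1$. Along a subsequence, $u_k\to u$ uniformly and $U_k\to U$ in $C^1_{\rm loc}$. Every compact subset of $\{u>0\}$ eventually lies in $\Omega_k$. So on $\{u>0\}$ we have $u=U$ and $u_k\to u$ locally in $C^1$. Define chords of $u$ as before.

Steps 1 and 2 are a version of Brock's local symmetry theorem.

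*Step 1: every chord of $u$ satisfies*

$$\nabla u(x^e)=\sigma_e\nabla u(x). \tag{8}$$

Call a chord transversal if $\partial_eu(x^e)<0$. The corresponding pairs $(x,e)$ form an open set. On this set $x^e$ is a $C^1$ function of $(x,e)$, and the chord endpoints for $u_k$ converge pointwise to $x^e$. Fatou's lemma and (7) give (8) almost everywhere on this set, and hence everywhere on it.

For an arbitrary chord, use the one-dimensional Sard theorem to choose $t_j\downarrow0$ such that $u(x+t_je)$ is a regular value of the restriction of $u$ to the chord. The chords from $x+t_je$ in direction $e$ are transversal, and their endpoints tend to $x^e$. So (8) holds in general. In particular, every chord is transversal.

*Step 2: spheres.* Suppose $u(x)>0$ and $a=\nabla u(x)\neq0$. On the hemisphere $\{e\cdot a>0\}$, differentiate $u(x+\ell(x,e)e)=u(x)$ with respect to $e$ in a direction $\xi\perp e$. By (8),

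$$-(a\cdot e)\,\partial_\xi\ell+\ell\,a\cdot\xi=0.$$

Thus $\ell/(a\cdot e)$ is constant, and the open chords from $x$ fill an open ball $B(x)$ with $x\in\partial B(x)$. Inside this ball $u>u(x)$. On its boundary $u=u(x)$ and $|\nabla u|=|a|$. In particular, $B(x)$ is a component of $\{u>u(x)\}$.

*Step 3: the limit profile.* Choose $t_0>0$ with $\omega(t_0)\le\kappa/2$. The segment $\{te_1:0<t\le t_0\}$ starts in $\Omega_k$, and $\partial_1u_k\ge\kappa/2$ as long as it stays there. It therefore never reaches $\partial\Omega_k$. Hence $u>0$ and $\partial_1u\ge\kappa/2$ on this segment.

The balls $B(te_1)$, $0<t<t_0$, all contain $t_0e_1$, so they increase as $t\downarrow0$. Their union is a ball in which $U=u>0$, and on whose boundary $U=0$ and $|\nabla U|\ge\kappa$. Translate so that this ball is $B_{R_0}(0)$.

Choose $\delta\in(0,R_0)$ such that the radial derivative of $U$ is negative on $\{||x|-R_0|\le\delta\}$, and choose $0<s_0<\min_{\overline B_{R_0-\delta}}u$. For $0\le s\le s_0$, the set $\{U>s\}\cap B_{R_0+\delta}$ is bounded by a radial graph that is $C^1$ in $(\theta,s)$. By Step 2 it is a ball $B_{R(s)}(z(s))$, with $|\nabla U|$ constant on its boundary.

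The functions $R$ and $z$ are $C^1$, being determined by the volume and the barycenter. Differentiating $U(z(s)+R(s)\theta)=s$ shows that $z'\cdot\theta+R'$ is negative and independent of $\theta$. Hence $z\equiv0$ and $R'<0$.

*Step 4: return to $u_k$.* For large $k$, the radial derivative of $U_k$ is negative on the annulus, $U_k<0$ on $\partial B_{R_0+\delta}$, and $U_k=u_k>s_0$ on $\overline B_{R_0-\delta}$.

Since $\Omega_k$ is connected, it is contained in $\{U_k>0\}\cap B_{R_0+\delta}$. The latter set is star-shaped and does not meet $\partial\Omega_k$, so it equals $\Omega_k$. The implicit function theorem now gives radial graphs $\rho_k\to R$ in $C^1(S\times[0,s_0])$.

Finally, the barycenters of $\{u_k>s_0\}$ tend to $0$. Translating them to $0$ preserves the convergence of $u_k$ and $U_k$, so this step applies to the translated functions as well. ∎

## 4. Nearly spherical level sets

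In Sections 4 and 5, $R$ is a fixed profile and $u$ is an admissible solution that is $\eta$-close to $R$, with $\eta$ sufficiently small. The constants $c,C$, and those in $O(\cdot)$, depend only on $N,g,s_0,R$. Any further dependence is shown by subscripts.

A bar denotes the mean over $S$. The symbol $\|\cdot\|$ denotes the $L^2$ norm for normalized measure on $S$ or $S\times S$. From now on $D=(\nabla_\theta,\partial_s)$. Put

$$\varphi=\rho-\bar\rho,\qquad n(s)=\|D\varphi(\cdot,s)\|,\qquad E(s)=\int_s^{s_0}n^2 .$$

Let $X=\rho\theta$. Differentiating $u(X)=s$ gives

$$a:=\nabla u(X)=\frac1{\rho_s}\Big(\theta-\frac{\nabla_\theta\rho}\rho\Big),\qquad\nu=\theta+O(\eta). \tag{9}$$

Poincaré's inequality on $S$ and integration in $s$ give

$$\|\varphi\|\le Cn,\qquad\max_{[s,s_0]}\|\varphi\|^2\le CE(s)\quad\text{for }s\le s_0/2. \tag{10}$$

Regard $H$ as a function of $(\theta,s)$, and set

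$$w=\rho^N/N,\qquad v_e=w-w\circ\sigma_e,\qquad k_e=H-H\circ\sigma_e,$$

where $\sigma_e$ acts on $\theta$.

For fixed $\theta$, the map $e\mapsto\sigma_e\theta$ is $4$-Lipschitz from $S$ onto $S$. The area formula therefore gives $|\phi(\theta)-\bar\phi|\le C\int_S|\phi(\theta)-\phi(\sigma_e\theta)|\,de$ for every function $\phi$ on $S$. Hence

$$\|\phi-\bar\phi\|_{L^r(S)}\le C\int_S\|\phi-\phi\circ\sigma_e\|_{L^r(S)}\,de\qquad(1\le r\le\infty). \tag{11}$$

At each level $s$ we have

$$\|H-\bar H\|+\|Dv_e\|\le Cn,\qquad\|v_e\|\le C\|\varphi\|,\qquad n^2\le C\int_S\|Dv_e\|^2de. \tag{12}$$

Indeed, (9) gives $|H-h(1/|\bar\rho_s|)|\le C|D\varphi|$. Also, $Dw=\rho^{N-1}D\rho$ and Poincaré's inequality show that $\|D(w-\bar w)\|$ is comparable to $n$. The first two bounds follow. For the third, apply (11) with $r=2$ to $w_s$ and to each spherical-harmonic component of $w$. Reflections preserve each eigenspace, so we may square, weight the components by their eigenvalues, and sum.

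Finally, consider distinct points $X=X(\theta,s)$ and $X_*=X(\theta_*,s)$, and let $e=(X_*-X)/|X_*-X|$. A star always denotes evaluation at $\theta_*$. Since $|X_*-X|\ge c|\theta_*-\theta|$,

$$|(X+X_*)\cdot e|=\frac{|\rho_*^2-\rho^2|}{|X_*-X|}\le C\frac{|\rho_*-\rho|}{|\theta_*-\theta|}\le C\eta. \tag{13}$$

### The left side of the chord inequality

**Lemma 7.** *For $0<s\le s_0/2$, we have $E(s)\le C\mathcal D(s)$.*

*Proof.* At each level define $\delta\geq0$ by

$$\delta^2=\int_S\int_{\{e\cdot\nu<0\}}\mathcal B\big(a,\sigma_e\nabla u(X^e)\big)\,de\,d\theta .$$

Since $dx=\rho^{N-1}|\rho_s|\,d\theta\,ds$, we have $\int_s^{s_0}\delta^2\le C\mathcal D(s)$.

*Step 1: distant points are joined by chords.* Suppose $|\theta-\theta_*|\ge\frac12$, and let $e$ be as in (13). Then $(X_*-X)\cdot e\ge c$, so (13) and (9) give $e\cdot\nu\le-c$ and $e\cdot\nu_*\ge c$. If a third point $\tilde X$ of the level set lay between $X$ and $X_*$, then (13) would give

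$$|X_*-X|=(X_*+\tilde X)\cdot e-(\tilde X+X)\cdot e=O(\eta),$$

which is impossible. Hence $X_*=X^e$.

On this region the map $\theta_*\mapsto e$ is therefore injective. Its Jacobian is comparable to $(e\cdot\nu_*)|X_*-X|^{1-N}\ge c$. Since $(a-a_*)\wedge e=(a-\sigma_ea_*)\wedge e$, we obtain

$$\big\|1_{\{|\theta-\theta_*|\ge1/2\}}\,(a-a_*)\wedge(X-X_*)\big\|\le C\delta. \tag{14}$$

*Step 2: a Korn-type inequality.* Write

$$a=\Lambda(X-z)+b,\qquad\Lambda=\frac{\overline{a\cdot\theta}}{\bar\rho}=\frac1{RR'}+O(\eta),\qquad z=\bar X-\frac{\bar a}\Lambda .$$

Then $\bar b=0$ and $\overline{b\cdot\theta}=0$. In the decomposition

$$(b-b_*)\wedge(\theta-\theta_*)=[b\wedge\theta+b_*\wedge\theta_*]-[b\wedge\theta_*+b_*\wedge\theta],$$

the second bracket has mean zero in each variable, so it is orthogonal to the first. Its squared norm is

$$2\Big(1-\frac1N\Big)\|b\|^2+2\big|\overline{b\otimes\theta}\big|^2-2\big(\overline{b\cdot\theta}\big)^2\ge\|b\|^2.$$

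Thus $\|(b-b_*)\wedge(\theta-\theta_*)\|^2\ge\|b\|^2$. The pairs with $|\theta-\theta_*|<\frac12$ contribute at most $\frac14\|b-b_*\|^2=\frac12\|b\|^2$ to the left side. For the remaining pairs, use

$$X-X_*=R(\theta-\theta_*)+O(\eta),\qquad(b-b_*)\wedge(X-X_*)=(a-a_*)\wedge(X-X_*).$$

Then (14) gives $\|b\|\le C\delta+C\eta\|b\|$, so $\|b\|\le C\delta$.

*Step 3: control of the centers.* By (9), the tangential and radial parts of $a=\Lambda(X-z)+b$ read

$$\nabla_\theta\rho=\Lambda\rho\rho_s\nabla_\theta(z\cdot\theta)+O(|b|),\qquad\frac1{\rho_s}=\Lambda\bar\rho+\Lambda(\varphi-z\cdot\theta)+b\cdot\theta .$$

Since $\Lambda\rho\rho_s=1+O(\eta)$, the first equation and Poincaré's inequality give

$$\|\varphi-z\cdot\theta\|_{H^1(S)}\le C(\eta|z|+\delta).$$

The second equation then gives the same bound for $\|\rho_s-(\Lambda\bar\rho)^{-1}\|$, and hence for $\|\varphi_s\|$. The first bound also implies $|z|\le C(n+\delta)$.

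Let $Y=N\,\overline{\varphi\theta}$, a $C^1$ function of the level. Since $z=N\,\overline{(z\cdot\theta)\theta}$, these estimates give

$$|Y-z|+|Y'|\le C(\eta n+\delta),\qquad n\le C(|z|+\delta).$$

Thus $n\le C(|Y|+\delta)$ for small $\eta$.

At level $s_0$ the barycenter condition says $\overline{\rho^{N+1}\theta}=0$. Expanding about $\bar\rho$ gives $|Y(s_0)|\le C\eta\|\varphi(s_0)\|$. Integrating $Y'$ and using (10), we get

$$\max_{[s,s_0]}|Y|^2\le C\eta^2E(s)+C\mathcal D(s).$$

Hence $E(s)\le C\eta^2E(s)+C\mathcal D(s)$, and the lemma follows. ∎

### The right side of the chord inequality

Define

$$I(s)=\int_S\int_Sk_e(\theta,s)\,v_e(\theta,s)\,d\theta\,de.$$

**Lemma 8.** *For $0<s<s_0$, we have $\mathcal D(s)\le-\frac14I(s)+C\eta\,n(s)^2$.*

*Proof.* Fix $s$. For $e\ne\pm\theta$, let $\xi$ be the unit vector in the direction of $e-(e\cdot\theta)\theta$, and set

$$M(\theta,e)=\sup_{0<|t|\le\pi}\frac{|\rho(\theta\cos t+\xi\sin t)-\rho(\theta)|}{|t|}.$$

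If $(\theta,e)$ is uniformly distributed, then $(\theta,\xi)$ is a uniformly distributed orthonormal pair. That distribution is invariant under rotating each pair within its own plane. The Hardy–Littlewood maximal inequality on each great circle therefore gives

$$\int_S\int_SM^2\,d\theta\,de\le C\|\nabla_\theta\rho\|^2\le Cn^2. \tag{15}$$

Let $e\cdot\nu<0$, and write $X^e=X(\theta^e,s)$ and $m=m(X,e)$. Both $\theta^e$ and $\sigma_e\theta$ lie on the great circle defining $M$. Together with (13), this gives

$$|m|+|\rho(\theta^e)-\rho(\theta)|+|\rho(\sigma_e\theta)-\rho(\theta)|\le CM,\qquad|m|\le C\eta.$$

The definition of $m$ gives the exact identities

$$X^e=\sigma_eX+2me,\qquad\rho(\theta^e)^2-\rho(\theta)^2=4m\,(m-X\cdot e).$$

The first implies $|\theta^e-\sigma_e\theta|\le C|m|$, so $\rho(\theta^e)=\rho(\sigma_e\theta)+O(\eta M)$. In the second, $m-X\cdot e=R|e\cdot\nu|+O(\eta)$. Hence

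$$m\,|e\cdot\nu|=\tfrac12\big(\rho(\sigma_e\theta)-\rho(\theta)\big)+O(\eta M).$$

The area element of the level set is $J\,d\theta$, with $J=R^{N-1}+O(\eta)$. Also $v_e=(R^{N-1}+O(\eta))(\rho-\rho\circ\sigma_e)$. It follows that $Jm|e\cdot\nu|=-\frac12v_e+O(\eta M)$. Since $v_{-e}=v_e$, integration over the hemisphere $\{e\cdot\nu<0\}$ gives

$$J\Psi=-\frac14\int_Sv_e\,de+O\Big(\eta\int_SM\,de\Big).$$

Insert this in (5) with $\gamma=\bar H$. The function $v_e$ is odd under $\sigma_e$, so $\int_S(H-\bar H)v_e=\frac12\int_Sk_ev_e$. The error term is at most $C\eta n^2$ by (12) and (15). ∎

## 5. The boundary layer

Let $K_s=S\times(0,s)$. We write $\zeta(s)$ for the trace of $\zeta$ on $S\times\{s\}$.

### A linear equation that does not involve $f$

For $w>0$, $\xi\in\mathbb R^N$ and $\tau<0$, set

$$\mathcal L(w,\xi,\tau)=|\tau|\,G\bigg(\frac{\sqrt{\rho^{2N-2}+\rho^{-2}|\xi|^2}}{|\tau|}\bigg),\qquad\rho=(Nw)^{1/N}.$$

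By (9), $G(\nabla u)\,dx=\mathcal L(w,Dw)\,d\theta\,ds$ and $\mathcal L_\tau(w,Dw)=H$.

The function $\mathcal L$ is $C^2$. At $\xi=0$, its Hessian in $(\xi,\tau)$ is diagonal, with positive entries $g(t)\rho^{-N-1}$ and $t^2g'(t)/|\tau|$, where $t=\rho^{N-1}/|\tau|$.

Let $\zeta\in C_c^1(K_{s_0})$. For small $|t|$, the function $w+t\zeta$ describes the level sets of a $C^1$ function $u_t$. This function equals $u$ outside a compact subset of $\{0<u<s_0\}$, and $\|u_t-u\|_\infty\le C_\zeta|t|$. Convexity, equation (1) and the layer-cake formula give

$$\int\big(G(\nabla u_t)-G(\nabla u)\big)\ge\int f(u)(u_t-u)=\int\big(F(u_t)-F(u)\big)+o(t)=t\int_{K_{s_0}}f\zeta+o(t),$$

where in the last integral $f$ is evaluated at the level variable.

Since $t$ may have either sign, $\int\nabla\mathcal L(w,Dw)\cdot(\zeta,D\zeta)=\int f\zeta$. Cutoffs in the level variable, followed by density, give

$$\int_{K_s}\nabla\mathcal L(w,Dw)\cdot(\zeta,D\zeta)=\int_{K_s}f\zeta+\Big[\int_SH\zeta\Big]_0^s\qquad\text{for all }\zeta\in H^1(K_s).$$

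The pair $(w\circ\sigma_e,H\circ\sigma_e)$ satisfies the same identity. On subtracting, $f$ cancels:

$$\mathfrak a_s(v_e,\zeta)=\int_Sk_e(s)\zeta(s)-\int_Sk_e(0)\zeta(0). \tag{16}$$

Here

$$\mathfrak a_s(v,\zeta)=\int_{K_s}\mathbf M\,(v,Dv)\cdot(\zeta,D\zeta),$$

and $\mathbf M$ is the average of $\nabla^2\mathcal L$ over the segment joining $(w,Dw)$ to $(w\circ\sigma_e,D(w\circ\sigma_e))$. For small $\eta$, the matrix $\mathbf M$ is symmetric and bounded, and its gradient block is positive definite, uniformly in $e$ and $u$.

### Linear estimates

We have $\int_{K_s}\zeta^2\le2s\int_S\zeta(s)^2+2s^2\int_{K_s}|D\zeta|^2$. Hence there is $\tau_1\in(0,s_0/4]$ such that

$$\mathfrak a_s(\zeta,\zeta)\ge c\|\zeta\|_{H^1(K_s)}^2-Cs\|\zeta(s)\|^2\qquad(0<s\le2\tau_1). \tag{17}$$

In particular, $\mathfrak a_s$ is coercive on $V_s=\{\zeta\in H^1(K_s):\zeta(s)=0\}$.

We also use the De Giorgi–Moser estimate in the following form. Let $0<\tau\le\tau_1$, $q_0>N-1$ and $\beta\in L^\infty(S)$. If $\zeta\in H^1(K_\tau)$ satisfies $\mathfrak a_\tau(\zeta,\phi)=\int_S\beta\,\phi(0)$ for all $\phi\in V_\tau$, then

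$$\|\zeta(0)\|_{L^\infty}\le C_{\tau,q_0}\big(\|\zeta\|_{L^2(K_\tau)}+\|\beta\|_{L^{q_0}}\big). \tag{18}$$

To reduce this to the interior estimate, assume without loss that $q_0<\infty$, and put $p_0=q_0N/(N-1)>N$. The trace maps $W^{1,p_0'}(K_\tau)$ boundedly into $L^{q_0'}(S)$. So $\int_S\beta\phi(0)=\int_{K_\tau}(W_0\phi+W\cdot D\phi)$ for some $(W_0,W)$ with $\|(W_0,W)\|_{L^{p_0}}\le C_{\tau,q_0}\|\beta\|_{L^{q_0}}$. Now reflect evenly across $S\times\{0\}$ and apply [GT, Theorem 8.17] in charts.

**Lemma 9.** *Let $0<\tau\le\tau_1$ and $\tau\le s\le2\tau$, and write $v=v_e$, $k=k_e$. Then*

$$c\int_\tau^s\|Dv\|^2\le\int_Sk(s)v(s)+C\tau\|v(s)\|^2+C_\tau\|k(0)\|_{L^1}^2, \tag{19}$$

*with $c,C$ independent of $\tau$. For $q,r$ as in Theorem 1,*

$$\|v(0)\|_{L^r}\le C_{\tau,q,r}\big(\|k(0)\|_{L^q}+\|v\|_{H^1(S\times(\tau,2\tau))}\big). \tag{20}$$

*Proof.* For bounded $\beta$, let $P\beta\in V_s$ be the Lax–Milgram solution of

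$$\mathfrak a_s(P\beta,\phi)=\int_S\beta\phi(0)\qquad\text{for all }\phi\in V_s.$$

Put $k_0=k(0)$ and $\psi=v+Pk_0$. Then $\psi(s)=v(s)$, and (16) shows that $\mathfrak a_s(\psi,\cdot)$ vanishes on $V_s$. By (18),

$$\|\psi(0)\|_{L^\infty}\le C_\tau\|\psi\|_{H^1(K_s)}. \tag{21}$$

Test (16) with $\psi$. Since $v-\psi\in V_s$ and $\mathfrak a_s$ is symmetric,

$$\int_Sk(s)v(s)=\mathfrak a_s(\psi,\psi)+\int_Sk_0\psi(0).$$

By (17), (21) and Young's inequality, $c\|\psi\|^2_{H^1(K_s)}$ is bounded by the right side of (19).

It remains to estimate $Pk_0$ away from level $0$. Let $W\in L^2$ be a vector field supported in $S\times[\tau,s]$. Let $\zeta\in V_s$ solve $\mathfrak a_s(\zeta,\phi)=\int W\cdot D\phi$ for all $\phi\in V_s$. Then $\|\zeta\|_{H^1}\le C\|W\|_{L^2}$, and (18) applies to $\zeta$ with $\beta=0$. Thus

$$\int W\cdot DPk_0=\mathfrak a_s(Pk_0,\zeta)=\int_Sk_0\zeta(0)\le C_\tau\|k_0\|_{L^1}\|W\|_{L^2}.$$

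So $\|DPk_0\|_{L^2(S\times(\tau,s))}\le C_\tau\|k_0\|_{L^1}$, which proves (19).

For (20), take $s=2\tau$ and let $T\beta=(P\beta)(0)$. The operator $T$ is symmetric. By (17), (18) and the trace theorem, it is bounded from $L^{q_0}$ to $L^\infty$ for $N-1<q_0\le\infty$. By duality it is bounded from $L^1$ to $L^{q_0'}$. Choosing $1/q_0=1/q-1/r$, the Riesz–Thorin theorem gives

$$\|Tk_0\|_{L^r}\le C_{\tau,q,r}\|k_0\|_{L^q}.$$

Let $\chi$ be the function of the level that vanishes on $[0,\tau]$ and increases linearly to $1$ at $2\tau$. Testing the equation for $\psi$ with $\psi-\chi v\in V_{2\tau}$ and using coercivity gives

$$\|\psi\|_{H^1(K_{2\tau})}\le C_\tau\|v\|_{H^1(S\times(\tau,2\tau))}.$$

Since $v(0)=\psi(0)-Tk_0$, estimate (20) follows from (21). ∎

### The local stability estimate

**Proposition 10.** *For every profile $R$ there is $\eta_0>0$ such that (2) and (3) hold for all admissible solutions that are $\eta_0$-close to $R$. The constants depend only on $N,g,s_0,R,q,r$.*

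*Proof.* The function $h$ is Lipschitz on an interval containing the boundary values of $|\nabla u|$, so

$$\|k_e(0)\|_{L^q}\le C\varepsilon_q. \tag{22}$$

Let $\tau\le\tau_1$ and $s\in[\tau,2\tau]$. Lemmas 7 and 8 give

$$c\int_s^{s_0}n^2\le-I(s)+C\eta\,n(s)^2.$$

Integrating (19) over $e$ and using (10), (12) and (22) gives

$$c\int_\tau^sn^2\le I(s)+C\tau E(\tau)+C_\tau\varepsilon_1^2.$$

Add these two inequalities, so that $I(s)$ cancels, and average over $s\in[\tau,2\tau]$. The result is

$$E(\tau)\le C\Big(\tau+\frac\eta\tau\Big)E(\tau)+C_\tau\varepsilon_1^2.$$

First fix $\tau$ with $C\tau\le\frac14$. Then take $\eta_0$ small enough for all the preceding arguments and for $C\eta_0/\tau\le\frac14$. We obtain $E(\tau)\le C\varepsilon_1^2$.

By (10), (12), (20) and (22), $\|v_e(0)\|_{L^r}\le C_{q,r}\varepsilon_q$ for every $e$. Hence (11) gives

$$\|w(0)-\bar w(0)\|_{L^r(S)}\le C_{q,r}\varepsilon_q.$$

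In polar coordinates, $\bar w(0)=R_\Omega^N/N$ and

$$|\Omega\Delta B_{R_\Omega}(0)|=\int_S|w(0)-\bar w(0)|.$$

This proves (2) and (3) with center $0$ in place of $z_\Omega$. Finally, $|z_\Omega|\le C|\Omega\Delta B_{R_\Omega}(0)|\le C\varepsilon_1$, so the center may be moved to $z_\Omega$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Suppose that (2), or (3) for some fixed $q,r$, holds with no uniform constant. Then there are admissible pairs $(\Omega_k,u_k)$ for which the left side exceeds $k$ times the defect.

By Lemma 5 the left sides are bounded, so the defects tend to zero. In particular $\varepsilon_1\to0$. By Proposition 6, after rigid motions a subsequence is $\eta_k$-close to a single profile, with $\eta_k\to0$. Proposition 10 then gives the estimate for all large $k$ in this subsequence, with a constant independent of $k$. This is a contradiction. ∎

**Proof of Corollary 2.** Since $f\ge0$ and $u\not\equiv0$, the weak and strong maximum principles give $u>0$. The pair is then admissible with $g(t)=t^{p-1}$, $\omega(t)=Lt^\alpha$ and $\kappa=3\mathbf c/4$. Apply (2), and (3) with $q=r=\infty$, using $\varepsilon_1\le C\varepsilon_\infty\le C\epsilon_0$. ∎

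**Proof of Proposition 3.** (a) For small $t>0$, let $u_t$ solve $-\Delta_pu_t=1$, with zero boundary values, in the ellipsoid

$$\Omega_t=\{(1+t)^{-2}x_1^2+x_2^2+\dots+x_N^2<1\}.$$

These solutions are uniformly $C^{1,\alpha}$ up to the boundary [L] and have convex superlevel sets [Sa].

The principal radii of curvature of $\partial\Omega_t$ lie in $[(1+t)^{-1},(1+t)^2]$. By Blaschke's rolling theorem, each boundary point has an inscribed tangent ball of radius $(1+t)^{-1}$ and an enclosing tangent ball of radius $(1+t)^2$. In a ball of radius $\varrho$, the solution has boundary gradient $(\varrho/N)^{1/(p-1)}$. The comparison principle therefore gives $\epsilon_0\le Ct$, with $\mathbf c=N^{-1/(p-1)}$.

On the other hand, the radial function of $\Omega_t$ is $1+t\theta_1^2+O(t^2)$, so $|\Omega_t\Delta B_{\Omega_t}|\ge ct$. By central symmetry and the Brunn–Minkowski inequality, no translate of the ball does better.

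(b) Let $\Gamma$ be harmonic in $\mathbb R^N\setminus\{0\}$ and homogeneous of degree $-2N$, with $\Gamma(-e_1)=1$. One can take the Kelvin transform of a suitable homogeneous harmonic polynomial of degree $N+2$. For small $\delta>0$, put $\phi(x)=\Gamma\big((x-(1+\delta)e_1)/\delta\big)$. Then

$$\|\phi\|_{L^r(S)}\ge c\,\delta^{(N-1)/r},\qquad\|\phi\|_{L^q(S)}+\|\nabla\phi\|_{L^q(S)}\le C\delta^{(N-1)/q-1}.$$

Fix $\delta$ and let $t\downarrow0$. The function $u=\frac12(1-|x|^2)+t\phi$ is a positive solution of $-\Delta u=N$, with zero boundary values, in a domain with radial function $1+t\phi+O(t^2)$. For small $t$ it is admissible with $d=3$, $\kappa=\frac12$ and $\omega(l)=2l$. Moreover,

$$|\nabla u|=1+t(\phi-\theta\cdot\nabla\phi)+O(t^2)\ \text{ on the boundary},$$

and $|z_\Omega|+|R_\Omega-1|\le Ct\|\phi\|_{L^1(S)}+O(t^2)$. So (3) would imply

$$\|\phi\|_{L^r(S)}\le C\big(\|\phi\|_{L^q(S)}+\|\nabla\phi\|_{L^q(S)}\big)$$

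with $C$ independent of $\delta$. If $\frac1q-\frac1r>\frac1{N-1}$, this fails as $\delta\to0$. ∎

## References

* [ABR] A. Aftalion, J. Busca, W. Reichel, *Approximate radial symmetry for overdetermined boundary value problems*, Adv. Differential Equations 4 (1999).
* [B] F. Brock, *Continuous rearrangement and symmetry of solutions of elliptic problems*, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).
* [BH] F. Brock, A. Henrot, *A symmetry result for an overdetermined elliptic problem using continuous rearrangement and domain derivative*, Rend. Circ. Mat. Palermo 51 (2002).
* [BNST] B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, *On the stability of the Serrin problem*, J. Differential Equations 245 (2008).
* [CMV] G. Ciraolo, R. Magnanini, V. Vespri, *Hölder stability for Serrin's overdetermined problem*, Ann. Mat. Pura Appl. 195 (2016).
* [CWZ] Cao, Wei, Zhan, work on Serrin-type symmetry in nonsmooth domains (2025), as cited in [ZZ].
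* [F] W. M. Feldman, *Stability of Serrin's problem and dynamic stability of a model for contact angle motion*, SIAM J. Math. Anal. 50 (2018).
* [GO] A. Gilsbach, M. Onodera, *Linear stability estimates for Serrin's problem via a modified implicit function theorem*, Calc. Var. PDE 60 (2021).
* [GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
* [L] G. M. Lieberman, *Boundary regularity for solutions of degenerate elliptic equations*, Nonlinear Anal. 12 (1988).
* [MP] R. Magnanini, G. Poggesi, *Nearly optimal stability for Serrin's problem and the Soap Bubble theorem*, Calc. Var. PDE 59 (2020).
* [Sa] S. Sakaguchi, *Concavity properties of solutions to some degenerate quasilinear elliptic Dirichlet problems*, Ann. Scuola Norm. Sup. Pisa 14 (1987).
* [St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
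* [ZZ] Y. Zhang, W. Zou, *Stability of Serrin-type overdetermined problems for the $p$-Laplacian and related operators*, arXiv, October 2026.
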